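# Curves through general points on complete intersections of index greater than half the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pan proved that, on a smooth complete intersection whose dimension is large compared with $m$, the stable rational curves of degree $m$ and fixed general modulus through $m$ general points form a smooth complete intersection. We extend this to higher degrees and arbitrarily many points, in a range that is optimal. The main step is that spaces of rational curves have the expected dimension on every smooth complete intersection whose index exceeds half its dimension. For hypersurfaces of degree $d$ in $\mathbb P^n$ this is the sharp condition $n\ge 2d-2$; the previous bound was exponential in $d$. In the same range we prove that fixed-domain Gromov–Witten invariants are asymptotically enumerative in every genus.

## 1. Introduction

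We work over $\mathbb C$. Let $X\subset\mathbb P^n$ be an **arbitrary** smooth complete intersection of dimension $N=n-c\ge1$, defined by forms $F_1,\dots,F_c$ of degrees $d_j\ge2$. As in [P1], we assume that $X$ is not a quadric hypersurface. Put
$$\iota=n+1-\sum d_j,\qquad \kappa=\sum(d_j-1)\ge2,\qquad \gamma=2\iota-N .$$
Then
$$\iota+\kappa=N+1,\qquad \gamma=\iota-\kappa+1=N+2-2\kappa\le \iota-1 .$$
For a hypersurface of degree $d$ we have $\gamma=n+3-2d$.

For $m\ge3$, let $\mathcal F_{e,m}$ be the fibre of
$$\overline{\mathcal M}_{0,m}(X,e)\longrightarrow \overline{\mathcal M}_{0,m}\times X^m$$
over $(t,p)$. Here $t=(t_1,\dots,t_m)$ is any tuple of distinct points of $\mathbb P^1$, and $p=(p_1,\dots,p_m)$ is general with respect to $t$. The expected dimension is
$$\delta=\delta(e,m)=\iota e-(m-1)N .$$
Since $\iota<N$, the conditions $m\geq 2$ and $\delta\ge0$ force $e\ge m$.

### Previous results

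**The fibres.** Pan [P1] treats $e=m$ and general $t$, assuming $N\ge m\kappa+2$. He proves that $\mathcal F_{m,m}$ is a smooth complete intersection in $\mathbb P^{n-m(c-1)}$. It is defined, for each $j$, by $m$ equations of each degree $2,\dots,d_j-1$ and one equation of degree $d_j$. Conics are treated in [P2]. For a given $X$, these results cover finitely many $m$. I know of no earlier extension to $e>m$.

**Dimension and irreducibility.** For general hypersurfaces, see [HRS, RY]. For every smooth hypersurface and all $e$, the best bound I know is $n+1>(2d-1)2^{d-1}$, due to Browning–Sawin [BS], following Browning–Vishe [BV]. Browning–Vishe–Yamagishi [BVY] treat complete intersections of equal degrees, also with point conditions, under another exponential bound. Stronger results are known in special cases: cubics [CS], the range $d\le(n+e)/(e+1)$ [BR], and lines, where Yu [Yu] recently proved the de Jong–Debarre conjecture.

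**Enumerativity.** Improving on [LP], Beheshti, Lehmann, Lian, Riedl, Starr and Tanimoto proved that fixed-domain Gromov–Witten invariants are asymptotically enumerative for every smooth hypersurface with $d\le(n+3)/3$. They expected this to hold for $d\le(n+1)/2$, and left the cubic fourfold open [BLLRST, §1.3].

### New results

**Theorem A.** *Let $m\ge3$.*

1. *If $0\le\delta<\gamma$, then $\mathcal F_{e,m}$ is a smooth complete intersection of dimension $\delta$ in*
$$\mathbb P^{\,n-m(c-1)+(n+1)(e-m)}.$$
*It is defined, for each $j$, by $m$ equations of each degree $2,\dots,d_j-1$ and $d_j(e-m)+1$ equations of degree $d_j$. Its boundary is a union of $m$ hyperplane sections with simple normal crossings.*
2. *Suppose $\gamma\ge3$. If $\delta<0$, then $\mathcal F_{e,m}$ is empty. If $\delta\ge\gamma$, its coarse space is not isomorphic to a complete intersection in any projective space.*

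For $e=m$ we have $\delta-\gamma=-(m-2)(\kappa-1)<0$. So part 1 contains Pan's description and weakens his hypothesis, which reads $\delta\ge m+2$, to $\delta\ge0$. His hypothesis implies $\gamma\ge3$. Thus, for every $X$ he considers, Theorem A determines exactly which $\mathcal F_{e,m}$ are complete intersections.

Whenever $\gamma\ge1$, part 1 applies to infinitely many pairs $(e,m)$, because $\delta(N,\iota+1)=0$ and $\delta(e+N,m+\iota)=\delta(e,m)$. For example, on any smooth cubic fourfold, $\mathcal F_{7,6}$ is a smooth curve in $\mathbb P^{11}$ cut out by six quadrics and four cubics.

**Theorem B.** *Suppose $\gamma\ge1$ and $e\ge1$.*

1. *The scheme $\operatorname{Mor}_e(\mathbb P^1,X)$ is a local complete intersection of pure dimension $\iota e+N$. The non-free maps have codimension at least $\gamma-1$. If $\gamma\ge2$, the scheme is integral.*
2. *Let $1\le m\le e$ and $\delta\ge0$. Fix distinct $t_i\in\mathbb P^1$ and general $p_i\in X$. The scheme of degree $e$ maps with $f(t_i)=p_i$ is a dense open subscheme of a reduced complete intersection $Z$, of the dimension and type given in Theorem A(1). The singular locus of $Z$ has dimension at most $\delta-\gamma$. If $\gamma\ge2$ and $\delta\ge1$, then $Z$ is normal and irreducible.*

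For hypersurfaces, this gives the expected dimension when $n\ge2d-2$ and irreducibility when $n\ge2d-1$.

The first bound is sharp for every $d$. Indeed, the Fermat hypersurface contains a linear space of dimension $k=\lfloor N/2\rfloor$. If $\gamma\le0$, then $k\ge\iota$, and maps into this space form a family of dimension $(k+1)e+k>\iota e+N$ for large $e$. Irreducibility can fail when $\gamma=1$: on a cubic threefold, multiple covers of lines form an extra component.

**Theorem C.** *Suppose $\gamma\ge1$, $\iota e=(m+g-1)N$, and $m\ge\max\{3,(N+2)g+1\}$. Then the general fibre of*
$$\overline{\mathcal M}_{g,m}(X,e)\to\overline{\mathcal M}_{g,m}\times X^m$$
*is finite and reduced, and consists of unobstructed maps with smooth domain. Hence the fixed-domain Gromov–Witten invariant is enumerative.*

For hypersurfaces the range is $d\le(n+2)/2$. This proves the expectation of [BLLRST] and includes cubic fourfolds. It is sharp: asymptotic enumerativity fails in positive genus for Fermat hypersurfaces with $(n+3)/2\le d\le n-1$ [BLLRST, §1.2]. In genus zero, Theorem A gives the number of maps as
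$$\prod_j\big((d_j-1)!\big)^m\,d_j^{\,d_j(e-m)+1}.$$
For the virtual counts, see [BP].

### Method and credit

We degenerate a family of maps until it acquires a base point. This is a form of Mori's bend-and-break (compare [HRS, RY]), and it produces a family of pairs of points joined by a line. If that family is large, it has the expected fibre dimension or less, and the degree drops by one at a cost of at most $\iota$ parameters. If it is small, the degree drops by two at a cost of at most $N+1\le2\iota$ parameters.

For hypersurfaces, Lemma 2.1 below is the key estimate of [Yu]. We use his cone construction and give a vanishing-theorem proof that works for complete intersections. Lemma 2.3 adapts the tangency argument of [BR]. The count in §4 follows the approach of [LP]. Spaces of sections were used for fixed-domain counts in [Li].

### Conventions

Write $\mathbb P^n=\mathbb P(V)$. For a subvariety $Y$, let $\hat Y\subset V$ be its affine cone and $\hat T_xY\subset V$ the tangent space to that cone over $x$. A set of negative dimension is empty.

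A map $f:\mathbb P^1\to X$ is *free* if $f^*T_X$ is globally generated; constant maps count as free. Let $\mathcal R$ be the scheme of pairs $([P],[Q])$ of distinct points such that all $F_j(uP+vQ)$ vanish identically in $u,v$. Let $\mathcal R^{\rm fr}$ be the open subscheme where the line is free. We use the following standard facts [Ko, II.3].

* Free maps of degree $e$ form a smooth scheme, and evaluation at a fixed point of $\mathbb P^1$ is smooth of relative dimension $\iota e$.
* Each projection $\mathcal R^{\rm fr}\to X$ is smooth of relative dimension $\iota-1$.
* Given $e$, every map $\mathbb P^1\to X$ of degree at most $e$ whose image contains a general point is free.

From now on we assume $\gamma\ge1$. This holds in all three theorems.

## 2. Families of lines

The spaces $\hat T_xX$ form a vector bundle $\mathcal K$ of rank $N+1$, with exact sequence
$$0\to\mathcal K\to V\otimes\mathcal O_X\xrightarrow{(dF_j)}\bigoplus_j\mathcal O_X(d_j-1)\to0. \tag{1}$$
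We have $\det\mathcal K=\mathcal O(-\kappa)$ and $\mathcal K/\mathcal O(-1)=T_X(-1)$.

**Lemma 2.1.** *Let $S$ be an irreducible closed family of lines on $X$ with $\dim S\ge N-1$, sweeping out a variety $Y$ of dimension $y$. Let $\beta$ be the Plücker degree of the Gauss map $x\mapsto\hat T_xY$ on a general line of $S$. Then $\beta\ge\kappa$.*

*Proof.* Let $\tilde S\to S$ be a projective resolution, $\pi:U\to\tilde S$ the universal line, and $h:U\to Y$ the evaluation. Put $H=h^*\mathcal O(1)$.

The Gauss map gives a rational map $U\dashrightarrow\mathbb P(\bigwedge^{y+1}V)$. As $U$ is smooth, this map is defined by a section $\omega$ of $\bigwedge^{y+1}V\otimes L$, for some line bundle $L$, whose zero set is exactly the indeterminacy locus. That locus has codimension at least two and misses $h^{-1}(Y_{\rm sm})$. In particular a general fibre of $\pi$ avoids it, so
$$L=H^\beta\otimes\pi^*A$$
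for a line bundle $A$ on $\tilde S$. Since $\hat T_xY\subset\hat T_xX$, the section $\omega$ lies in $\bigwedge^{y+1}h^*\mathcal K\otimes L$.

Put $k=N-y$. Take a general $x\in Y$ and a component $T$ of $h^{-1}(x)$. Then $T$ is smooth and projective of dimension $\dim S+1-y\ge k$, and $T\to S$ is generically injective. Both $h$ and the Gauss map are constant on $T$. Hence $H|_T$ and $L|_T$ are trivial, and so is $\pi^*A|_T$.

Pull everything back to $\Lambda=T\times_{\tilde S}U$, a smooth projective variety of dimension at least $k+1$. On $\Lambda$ we have $L\cong H^\beta$. The bundle $H$ is nef and big, because $\Lambda$ maps generically finitely onto a cone with vertex $x$. The section $\omega$ is nonzero along the section $T\subset\Lambda$. We obtain a nonzero section of
$$\textstyle\bigwedge^{y+1}\mathcal K\otimes H^\beta\cong\bigwedge^k\mathcal K^\vee\otimes H^{\beta-\kappa}.$$

With $\mathcal E=\bigoplus_jH^{1-d_j}$, the dual of (1) gives the Koszul resolution
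$$\textstyle0\to\operatorname{Sym}^k\mathcal E\to\operatorname{Sym}^{k-1}\mathcal E\otimes V^\vee\to\cdots\to\bigwedge^kV^\vee\otimes\mathcal O_\Lambda\to\bigwedge^k\mathcal K^\vee\to0 .$$
Suppose $\beta<\kappa$ and twist by $H^{\beta-\kappa}$. Each of the $k+1$ resolving terms becomes a sum of negative powers of $H$. By Kawamata–Viehweg vanishing, these have no cohomology in degrees less than $\dim\Lambda$, hence none in degrees $0,\dots,k$. So the last term has no nonzero section, a contradiction. ∎

**Proposition 2.2.** *Let $R\subset\mathcal R$ be an irreducible closed subset with $\dim R\ge N$. Let $\tau$ be the dimension of the fibre of the second projection $R\to X$ over a general point of its image. Then $\tau\le\iota-1$.*

*Proof.* Let $S$ be the closure of the family of lines spanned by pairs in $R$. Let $Y$ be the variety they sweep out, and $y=\dim Y$. Then $\dim S\ge\dim R-2\ge N-2$.

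Suppose $\dim S=N-2$. Then $R$ is the whole irreducible $N$-dimensional set of pairs of distinct points on lines of $S$. Hence $\tau=N-y$. Also $\tau\le y$, so $\tau\le N/2<\iota$.

Suppose $\dim S\ge N-1$. Let $\hat R\subset V\times V$ be the set of pairs of vectors representing points of $R$. The map $\hat R\to\hat Y$, $(P,Q)\mapsto P+Q$, is dominant. At a general point $(P,Q)$, the tangent space $\Theta\subset V\oplus V$ of $\hat R$ therefore surjects onto $\hat T_{[P+Q]}Y$.

The subspace $\Theta\cap(V\oplus0)$ has dimension at least $\tau+1$ and maps injectively. So we can choose $(P_i',Q_i')\in\Theta$, for $0\le i\le y$, such that the $P_i'+Q_i'$ form a basis of $\hat T_{[P+Q]}Y$ and $Q_i'=0$ for $i\le\tau$.

For every $u$, the map $(P,Q)\mapsto P+uQ$ also sends $\hat R$ into $\hat Y$. Hence the nonzero polynomial
$$\bigwedge_{i=0}^y(P_i'+uQ_i')$$
represents the Gauss map of $Y$ at $[P+uQ]$ for general $u$. Its degree is at most $y-\tau$. Lemma 2.1 gives $\kappa\le y-\tau$, so $\tau\le N-\kappa=\iota-1$. ∎

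**Lemma 2.3.** *The non-free lines on $X$ form a family of dimension at most $N+\kappa-3$.*

*Proof.* First, a hyperplane is tangent to $X$ at only finitely many points. Otherwise, by the dual of (1), its equation would give a nonzero section of $\bigoplus\mathcal O(1-d_j)$ on a projective curve.

A line $\ell$ is non-free exactly when $H^1(\mathcal K|_\ell)\ne0$. By (1), this means that there are functionals $\lambda_j$ on $H^0(\mathcal O_\ell(d_j-1))$, not all zero, with $\sum_j\lambda_j(dF_j|_\ell)=0$ in $V^\vee$. For a basis $(P,Q)$ of $\hat\ell$, write
$$dF_j(uP+vQ)=\sum_{k=0}^{d_j-1}u^kv^{d_j-1-k}G_{jk}(P,Q),\qquad\lambda_{jk}=\lambda_j(u^kv^{d_j-1-k}).$$
Here $G_{j0}=dF_j(Q)$ and $G_{j,d_j-1}=dF_j(P)$. Powers of linear forms span $H^0(\mathcal O_\ell(d_j-1))$. So for a general basis, $\lambda_{j0}\ne0$ whenever $\lambda_j\ne0$.

Call an array $\lambda=(\lambda_{jk})_{0\le k\le d_j-2}\in\mathbb C^\kappa$ *admissible* if it is nonzero and each nonzero row has $\lambda_{j0}\ne0$. Put
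$$G_\lambda=\sum_j\sum_{k\le d_j-2}\lambda_{jk}G_{jk},\qquad
\Sigma_\lambda=\big\{(P,Q)\in(\hat X\setminus0)\times\hat X:\ G_\lambda(P,Q)|_{\hat T_{[P]}X}=0\big\}.$$
A general basis of each non-free line thus lies in $\Sigma_\lambda$ for some admissible $\lambda$.

We claim that $\dim\Sigma_\lambda\le N+2$. Let $d$ be the largest $d_j$ among the nonzero rows. As a polynomial in $Q$, the form $G_\lambda$ has leading part
$$\eta(Q)=\sum_{d_j=d}\lambda_{j0}\,dF_j(Q).$$
This is nonzero for $[Q]\in X$, since $X$ is smooth.

Let $\Sigma$ be a component of $\Sigma_\lambda$ of dimension greater than $N+1$. Its nonempty fibres over $P$ have positive dimension. Its closure in $(\hat X\setminus0)\times\mathbb P(V\oplus\mathbb C)$ therefore meets the divisor at infinity, in dimension $\dim\Sigma-1$. At a point $(P,[Q])$ of this intersection, $[Q]\in X$ and the hyperplane $\eta(Q)$ is tangent to $X$ at $[P]$. For each $[Q]$ there are finitely many such $[P]$. So the intersection has dimension at most $N+1$, proving the claim.

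The set $\Sigma_\lambda$ depends only on $[\lambda]\in\mathbb P^{\kappa-1}$. The union over admissible $\lambda$ is therefore a constructible set of dimension at most $N+\kappa+1$. Each line has a four-dimensional family of bases, and the lemma follows. ∎

## 3. Dimensions of spaces of maps

Let $C$ be a smooth projective curve of genus $g$. For a line bundle $L$ on $C$, put
$$\mathcal Q(L)=\{s\in H^0(C,L)\otimes V:\ F_j(s)=0\text{ for all }j\}.$$
Also put $\rho(e)=\iota e+N+1$.

### The degeneration

Fix a point $o\in C$, a local coordinate $z$ at $o$, and a trivialization of $L$ near $o$. We write a section vanishing at $o$ as $z\sigma$, and regard $\sigma$ as a section of $L(-o)\otimes V$.

Let $M\subset\mathcal Q(L)$ be an irreducible closed cone whose general member does not vanish at $o$. Let $\tilde M\subset M\times X$ be the closure of the graph of $s\mapsto[s(o)]$.

On $\tilde M$, the value $s(o)$ is a nonzero section of the pullback of $\mathcal O_X(-1)$. It has zeros, because $\tilde M$ is closed and stable under scaling $s$. Choose an irreducible component $D$ of its zero set. Then
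$$\dim D=\dim M-1 .$$
We view $D$ as a closed subset of $\mathcal Q(L(-o))\times X$, with points $(\sigma,x)$. It is stable under scaling $\sigma$, so it contains a point $(0,x)$.

Let $M'$ be the closure of the image of $D$ in $\mathcal Q(L(-o))$. Let $\Gamma\subset X\times V$ be the closure of its image under $(\sigma,x)\mapsto(x,\sigma(o))$.

Given $(\sigma,[P])\in D$, choose a holomorphic disc $\epsilon\mapsto(s_\epsilon,[P_\epsilon])$ in $\tilde M$ centred there, with $s_\epsilon(o)\ne0$ for $\epsilon\ne0$. Near $o$ we can write
$$s_\epsilon(z)=a_\epsilon P_\epsilon+z\sigma_\epsilon(z),\qquad a_0=0,\quad P_0=P,\quad\sigma_0=\sigma. \tag{2}$$
For fixed $u\ne0$, substituting $z=a_\epsilon/u$ gives $F_j(uP_\epsilon+\sigma_\epsilon(a_\epsilon/u))=0$. Letting $\epsilon\to0$, we get
$$F_j(uP+\sigma(o))=0\quad\text{for all }u\text{ and }j. \tag{3}$$

**Lemma 3.1.** *At least one of the following holds.*

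* **(a)** $\dim M\le N+1+\dim\mathcal Q(L(-2o))$.
* **(b)** $\dim M\le1+\dim\mathcal Q(L(-o))$.
* **(c)** $\dim M\le\iota+\dim M'$, *and a general $(\sigma,x)\in D$ has $\sigma(o)\neq0$ and $(x,[\sigma(o)])\in\mathcal R$.*

*Proof.* Suppose $\dim\Gamma\le N$. The fibre of $D\to\Gamma$ through a point $(0,x)$ has dimension at least $\dim M-1-N$. It embeds in $\mathcal Q(L(-2o))$, which gives (a).

Suppose $\dim\Gamma\ge N+1$. Then $\sigma(o)\ne0$ at a general point of $D$. If $x=[\sigma(o)]$ there, then $D\to M'$ is generically injective, which gives (b).

Otherwise, by (3), the pairs $(x,[\sigma(o)])$ with distinct entries are dense in an irreducible closed set $R\subset\mathcal R$, and $\dim R\ge\dim\Gamma-1\ge N$. For general $\sigma\in M'$, the point $[\sigma(o)]$ is general in the second projection of $R$. By Proposition 2.2, the fibre of $D\to M'$ over $\sigma$ has dimension at most $\iota-1$. This gives (c). ∎

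**Proposition 3.2.** *If $\deg L=e\ge-1$, then $\dim\mathcal Q(L)\le\rho(e)$. Consequently, for $e\ge0$,*
$$\dim\operatorname{Mor}_e(C,X)\le\iota e+N+g .$$

*Proof.* For $e=-1$ we have $\mathcal Q(L)=\{0\}$ and $\rho(-1)=\kappa$. For $e=0$, the set $\mathcal Q(L)$ is $\{0\}$ or $\hat X$.

Let $e\ge1$ and let $M$ be a component of $\mathcal Q(L)$. If all its members vanish at $o$, apply induction directly. Otherwise apply Lemma 3.1 and induction, using $N+1\le2\iota$ in case (a).

For the last assertion, divide by scalars and let $L$ vary in $\operatorname{Pic}^e(C)$. ∎

**Proposition 3.3.** *The non-free maps in $\operatorname{Mor}_e(\mathbb P^1,X)$ form a set of dimension at most $\iota e+N-(\gamma-1)$.*

*Proof.* Take $C=\mathbb P^1$ with affine coordinate $z$, and $o=0$. Let $\mathcal B_e\subset\mathcal Q(\mathcal O(e))$ be the closed cone of sections that vanish somewhere or define a non-free map. Since $\gamma-1=\iota-\kappa$, it suffices to prove
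$$\dim\mathcal B_e\le\rho(e-1)+\kappa .$$
We use induction, starting from $\mathcal B_0=\{0\}$.

Let $M$ be a component of $\mathcal B_e$, with $e\ge1$. If all its members vanish at $o$, the bound follows from Proposition 3.2. The same is true in cases (a) and (b) of Lemma 3.1, since $N+1=\iota+\kappa$. In case (c) with $M'\subset\mathcal B_{e-1}$, the bound follows by induction.

In the remaining case, for general $(\sigma,[P])\in D$, the section $\sigma$ has no zeros and defines a free map of degree $e-1$. Moreover $P$ and $\sigma(0)$ span a line $\ell\subset X$. We claim that $\ell$ is not free.

With the notation of (2), consider the family of curves $C_\epsilon=\{zu=a_\epsilon\}$, closed up in $\mathbb P^1_z\times\mathbb P^1_u$. Use the formula $[uP_\epsilon+\sigma_\epsilon(z)]$ near $z=0$ and the formula $[s_\epsilon(z)]$ away from $z=0$. They agree on the overlap and have no base points on $C_0$. For small $\epsilon$ they therefore define a family of maps to $X$.

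The central member is the nodal union of $[\sigma]$ and $\ell$. The other members are the maps $[s_\epsilon]$, and these $s_\epsilon$ have no zeros. If $\ell$ were free, the pullback of $T_X$ to $C_0$ would be globally generated with vanishing $H^1$. The nearby maps would then be free, contrary to $s_\epsilon\in\mathcal B_e$. This proves the claim.

By Lemma 2.3, $\dim\Gamma\le(N+\kappa-3)+3$. The sections $\sigma$ that define free maps of degree $e-1$ and have a given value $\sigma(0)$ form a set of dimension at most $\iota(e-1)$. Therefore
$$\dim M=1+\dim D\le1+N+\kappa+\iota(e-1)=\rho(e-1)+\kappa.\qquad∎$$

## 4. Imposing general points

Fix distinct points $t_1,\dots,t_m\in C$ and a degree $e$.

For $p\in X^m$, a *$p$-datum* is a pair $(f,E)$, where $f:C\to X$ is a morphism and $E$ is an effective divisor with $\deg f+\deg E=e$. Writing $\mu_i=\operatorname{mult}_{t_i}E$, we require:

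* if $\mu_i=0$, then $f(t_i)=p_i$;
* if $\mu_i=1$, then $f(t_i)=p_i$ or $(p_i,f(t_i))\in\mathcal R$.

A stable map over $((C,t),p)$ determines a $p$-datum. Its domain is $C$ with rational trees attached, and the $i$-th marking is either $t_i$ or lies on the tree attached at $t_i$. Let $f$ be the restriction to $C$, and let $E$ record the degrees of the trees at their attaching points. The conditions hold because a tree of degree zero maps to a point and a tree of degree one maps onto a line.

Given a datum, put
$$I_0=\{i:f(t_i)=p_i\},\qquad I_1=\{i\notin I_0:\mu_i=1\},\qquad I_2=\{i\notin I_0:\mu_i\ge2\},$$
and $m_k=|I_k|$. Write
$$E=\sum_{I_1}t_i+2\sum_{I_2}t_i+E',$$
where $E'$ is effective of degree $b$. The *type* of the datum is $(I_0,I_1,I_2,b)$. There are finitely many types, and $f$ has degree $e_0=e-m_1-2m_2-b$.

**Lemma 4.1.** *Fix a type and a locally closed set $M\subset\operatorname{Mor}_{e_0}(C,X)$ of dimension at most $\iota e_0+N(1-g)+\xi$. For general $p$, the $p$-data of this type with $f\in M$ form a set of dimension at most*
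$$\iota e-(m+g-1)N+\xi-m_1-\gamma m_2-(\iota-1)b. \tag{4}$$

*Proof.* We may restrict to those $p$ for which all lines through each $p_i$ are free. Given $f$, the point $p_i$ is determined if $i\in I_0$. It has at most $\iota-1$ parameters if $i\in I_1$, and at most $N$ if $i\in I_2$. The divisor $E'$ has at most $b$ parameters. So the triples $(f,E,p)$ form a set of dimension at most $\dim M+(\iota-1)m_1+Nm_2+b$. Subtracting $mN$ gives (4). ∎

When $C=\mathbb P^1$, call a datum *good* if $m_2=b=0$ and $f$ is free, and *bad* otherwise.

**Corollary 4.2.** *Let $C=\mathbb P^1$, let $m\ge1$, and let $p$ be general. The bad data form a set of dimension at most $\delta-\gamma$. If $\delta<0$, there are no data.*

*Proof.* By Proposition 3.2 we may always take $\xi=0$ in (4). This proves the last assertion. Since $\iota-1\ge\gamma$, it also proves the bound when $m_2>0$ or $b>0$.

Suppose $m_2=b=0$ and $f$ is not free. Then $f$ misses every $p_i$, so $m_1=m\ge1$. By Proposition 3.3 we may take $\xi=1-\gamma$, and (4) is again at most $\delta-\gamma$. ∎

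## 5. The equations, and proof of Theorem B

Let $C=\mathbb P^1$, $1\le m\le e$ and $\delta\ge0$. Choose an affine coordinate $z$ in which all $t_i$ are finite, and write $p_i=[P_i]$. Let
$$W=\mathbb C^m\oplus V[z]_{\le e-m}.$$
For $w=(a_1,\dots,a_m,v)\in W$ put
$$\phi_w(z)=\sum_{i=1}^m\frac{a_iP_i}{z-t_i}+v(z),\qquad s_w=\phi_w\prod_i(z-t_i).$$
The map $w\mapsto s_w$ identifies $W$ with the space of sections $s$ of $\mathcal O(e)\otimes V$ such that $s(t_i)\in\mathbb CP_i$ for all $i$.

Since $F_j(P_i)=0$, we can write
$$F_j(uP_i+Q)=\sum_{k=0}^{d_j-1}u^kF_{ijk}(Q).$$
Substitute $u=a_i/(z-t_i)$ and $Q=\phi_w-a_iP_i/(z-t_i)$, which is regular at $t_i$. This shows that, for $k\geq1$, the coefficient of $(z-t_i)^{-k}$ in $F_j(\phi_w)$ is divisible by $a_i^k$. The partial fraction expansion therefore has the form
$$F_j(\phi_w)=\sum_{i=1}^m\sum_{k=1}^{d_j-1}\frac{a_i^k\,A_{ijk}(w)}{(z-t_i)^k}+\sum_{l=0}^{d_j(e-m)}B_{jl}(w)\,z^l, \tag{5}$$
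with $A_{ijk}$ homogeneous of degree $d_j-k$ and $B_{jl}$ homogeneous of degree $d_j$. The same substitution shows that
$$A_{ijk}(w)=F_{ijk}(\phi_w(t_i))\quad\text{on the hyperplane }a_i=0. \tag{6}$$

Define
$$Z=\{A_{ijk}=0,\ B_{jl}=0\}\subset\mathbb P(W).$$
The dimension of $\mathbb P(W)$ minus the number of equations is
$$m-1+(n+1)(e-m+1)-m\kappa-\sum_j\big(d_j(e-m)+1\big)=\delta .$$
So $Z$ is nonempty, and every component has dimension at least $\delta$.

Fix $I\subset\{1,\dots,m\}$. Consider the locus where $a_i=0$ for $i\in I$ and $a_i\ne0$ for $i\notin I$. By (5) and (6), its intersection with $Z$ is defined scheme-theoretically by the identities
$$F_j(\phi_w)\equiv0,\qquad F_j(uP_i+\phi_w(t_i))\equiv0\quad(i\in I). \tag{7}$$

Associate to $[w]$ the zero divisor $E$ of $s_w$ and the morphism $f=[s_w]$. Then $\mu_i=0$ exactly when $a_i\ne0$. If $a_i=0$, then $\mu_i=1$ exactly when $\phi_w(t_i)\ne0$, and in that case $f(t_i)=[\phi_w(t_i)]$. Thus (7) shows that *the points of $Z$ correspond bijectively to the $p$-data.*

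**Lemma 5.1.** *For general $p$, the scheme $Z$ is smooth of dimension $\delta$ at every good datum. The hyperplanes $a_i=0$ through such a point cut out smooth divisors crossing normally there.*

*Proof.* Fix $I$. The good data with $I_1=I$ form an open subscheme $Z_I$ of $Z\cap\{a_i=0:i\in I\}$. It is defined by requiring that $s_w/\prod_{i\in I}(z-t_i)$ have no zeros and give a free map $f$ with $f(t_i)\ne p_i$ for $i\in I$.

Consider the scheme of tuples $(f,(x_i)_{i\in I})$ with $f$ free of degree $e-|I|$ and $(x_i,f(t_i))\in\mathcal R^{\rm fr}$. It is smooth of pure dimension
$$\iota(e-|I|)+N+(\iota-1)|I|=\iota e+N-|I|.$$
Map it to $X^m$ using $x_i$ for $i\in I$ and $f(t_i)$ for $i\notin I$. All lines through the $p_i$ are free, so (7) identifies the fibre over $p$ with the scheme $Z_I$. By generic smoothness, $Z_I$ is empty or smooth of pure dimension $\delta-|I|$.

At a point of $Z_I$, imposing $|I|$ linear conditions on the tangent space of $Z$ thus leaves dimension $\delta-|I|$. Since $Z$ has dimension at least $\delta$ there, it is smooth of dimension $\delta$, and the conditions are independent. ∎

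**Proof of Theorem B(2).** By Corollary 4.2 and Lemma 5.1, $Z$ has pure dimension $\delta$ and is smooth outside a set of dimension at most $\delta-\gamma$. So it is a generically reduced complete intersection, and hence reduced.

The equations form a regular sequence. In particular, the $mc$ linear forms $A_{i,j,d_j-1}$ are independent. Eliminating them gives the ambient space and the degrees listed in Theorem A(1).

Every map with $f(t_i)=p_i$ is free, so the scheme of such maps of degree $e$ is $Z_\emptyset$. Its complement consists of the bad data and the $Z_I$ with $I\neq\emptyset$, and has dimension less than $\delta$. Thus $Z_\emptyset$ is dense.

If $\gamma\ge2$, then $Z$ is normal by Serre's criterion. If also $\delta\ge1$, then $Z$ is connected, being a complete intersection, and hence irreducible. ∎

**Proof of Theorem B(1).** The scheme $\operatorname{Mor}_e(\mathbb P^1,X)$ is cut out by $\sum(d_je+1)$ equations in an open subset of $\mathbb P^{(n+1)(e+1)-1}$. So its components have dimension at least $\iota e+N$. It is nonempty by part 2 with $m=1$. Proposition 3.2 shows that it is a local complete intersection of exactly that dimension. Proposition 3.3 gives the bound on the non-free locus.

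Suppose $\gamma\ge2$. Every component then contains free maps. Hence the scheme is generically smooth, so reduced, and every component dominates $X$ under evaluation at $t_1$. By part 2 with $m=1$, the general fibre of this evaluation is irreducible. So there is only one component. ∎

## 6. Proof of Theorem A

We use the following result of Givental ([Gi, Main Lemma]; see also [LLY, Lemma 2.6]). There is a morphism
$$\overline{\mathcal M}_{0,0}(\mathbb P^n\times\mathbb P^1,(e,1))\to\mathbb P\big(H^0(\mathcal O(e))\otimes V\big).$$
It sends the graph of $f$ with trees attached to the section that induces $f$ and vanishes at each attaching point to order equal to the degree of the tree.

Write $\mathcal F=\mathcal F_{e,m}$. Stabilization maps the universal curve over $\mathcal F$ to the fixed curve $\mathbb P^1$. Combining this with the map to $X$, forgetting the markings, and applying Givental's morphism gives
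$$\psi:\mathcal F\to\mathbb P\big(H^0(\mathcal O(e))\otimes V\big).$$
On points, $\psi$ sends a stable map to its $p$-datum.

**Part 1.** Suppose $0\le\delta<\gamma$. By Corollary 4.2 all data are good, so $Z$ is smooth.

*Each good datum comes from exactly one stable map.* A tree carries at most one marking, so stability excludes trees of degree zero. Hence there are trees only at the $t_i$ with $i\in I_1$, and each has exactly one noncontracted component, of degree one.

By stability, a maximal connected contracted subcurve of such a tree would have to contain the marking, meet the line, and meet the central $\mathbb P^1$. This would force $f(t_i)=p_i$, which is false. So the tree is just the line from $f(t_i)$ to $p_i$, marked at $p_i$.

Conversely, attaching these lines to $f$ gives a stable map, and it has no nontrivial automorphisms. Thus $\mathcal F$ is a projective scheme and $\psi$ maps its points bijectively onto those of $Z$.

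*The scheme $\mathcal F$ is smooth.* All components of these stable maps are free, so the pullback of $T_X$ has vanishing $H^1$. At such a point, $\overline{\mathcal M}_{0,m}(X,e)$ is smooth over the stack $\mathfrak M_{0,m}$ of prestable curves.

The stabilization map $\mathfrak M_{0,m}\to\overline{\mathcal M}_{0,m}$ is smooth over $\mathcal M_{0,m}$. Indeed, both stacks are smooth, and moving the special points of the central component gives local sections.

So the locus of stable maps over $t$ with vanishing $H^1$ is smooth, of the expected dimension $\iota e+N$. By generic smoothness, its fibre $\mathcal F$ over the general point $p$ is smooth of pure dimension $\delta$.

As $\mathcal F$ is reduced, $\psi$ factors through $Z$. A bijective morphism between smooth projective complex schemes is an isomorphism, by Zariski's main theorem. Hence $\mathcal F\cong Z$. The boundary is $\{a_1\cdots a_m=0\}$, which has simple normal crossings by Lemma 5.1.

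**Part 2.** If $\delta<0$, then $\mathcal F$ is empty by Corollary 4.2.

Suppose $\delta\ge\gamma\ge3$. Then $\delta(e-2,m-1)=\delta-\gamma\ge0$, so $e-2\ge m-1$. Theorem B(2) gives a map $f$ of degree $e-2$ with $f(t_i)=p_i$ for $i<m$.

The points of $X$ that equal a given point, or are joined to it by a line in $X$, are cut out in $X$ by $\kappa$ equations. Since $N-2\kappa=\gamma-2\ge1$, infinitely many points $x$ are joined by lines to both $f(t_m)$ and $p_m$. For each such $x$, attach to $f$ at $t_m$ the chain of two lines from $f(t_m)$ to $x$ to $p_m$, with the last marking at $p_m$. These are distinct points of $\mathcal F$ with the same datum $(f,2t_m)$. So $\psi$ is not finite.

On the other hand, the image of $\psi$ contains $Z_\emptyset$, which has dimension $\delta$. So $\psi$ is not constant, and $\dim\mathcal F\ge3$.

Any complete intersection of dimension at least three in projective space is connected and has Picard group generated by $\mathcal O(1)$ [SGA2, XII, Cor. 3.7]. Every morphism from it to a projective space is therefore finite or constant. Since $\psi$ factors through the coarse space of $\mathcal F$, that space is not a complete intersection. ∎

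## 7. Proof of Theorem C

Fix a general pointed curve $(C,t)$ of genus $g$. Then no nonzero holomorphic differential vanishes at $g$ of the $t_i$. The desired property of the fibre is constructible, so it suffices to prove it for $p$ general with respect to $(C,t)$.

Let $(f,E)$ be the datum of a stable map in the fibre. By Proposition 3.2, Lemma 4.1 applies with $\xi=(N+1)g$. Since $\iota e=(m+g-1)N$, we get
$$m_1+\gamma m_2+(\iota-1)b\le(N+1)g .$$
Hence $m_0\ge m-(N+1)g\ge g+1$. Relabel so that $1,\dots,g+1\in I_0$.

Consider the evaluation $\operatorname{Mor}_{e_0}(C,X)\to X^{g+1}$. In characteristic zero, the locus where the map on Zariski tangent spaces is not surjective has non-dense image. As $p$ is general, the map
$$H^0(C,f^*T_X)\to\bigoplus_{i=1}^{g+1}T_{p_i}X$$
is therefore surjective. Choose sections $\theta_1,\dots,\theta_N$ that vanish at $t_1,\dots,t_g$ and form a basis at $t_{g+1}$.

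Let $\lambda:f^*T_X\to\omega_C$ be any homomorphism. Each differential $\lambda(\theta_k)$ vanishes at $t_1,\dots,t_g$, so it is zero. The $\theta_k$ generically span $f^*T_X$, so $\lambda=0$. By Serre duality, $H^1(C,f^*T_X)=0$.

Thus $f$ lies in the unobstructed open subset of $\operatorname{Mor}_{e_0}(C,X)$, to which Lemma 4.1 applies with $\xi=0$. This forces $m_1=m_2=b=0$. So $E=0$, and by stability the domain is $C$.

The fibre is therefore the general fibre of the evaluation map from the unobstructed locus of $\operatorname{Mor}_e(C,X)$ to $X^m$. That locus is smooth of dimension $\iota e+N(1-g)=mN$. By generic smoothness, the fibre is finite and reduced. ∎
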